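\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage{hyperref}

\newtheorem{theoremi}{Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definitioni}[theoremi]{Definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cons}[theorem]{Construction}
\newtheorem{variant}[theorem]{Variant}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E_\infty}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\G}{\mathbf G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\mM}{\mathcal M}
\newcommand{\mX}{\mathcal X}
\newcommand{\sF}{\mathscr F}
\newcommand{\m}{\mathfrak m}
\newcommand{\MFG}{\mathcal M_{\mathrm{FG}}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MUP}{\mathrm{MUP}}
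\newcommand{\BP}{\mathrm{BP}}
\newcommand{\MUG}{\mathrm{MU}^{(\!(G)\!)}}
\newcommand{\BPG}[2]{\mathrm{BP}^{(\!(#1)\!)}\langle #2\rangle}
\newcommand{\two}{\langle 2\rangle}
\newcommand{\ps}[1]{[\![#1]\!]}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\GL}{GL}

\title[Connective higher real K-theories are not commutative]
{Connective higher real K-theories are not commutative above height three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Hill--Hopkins--Ravenel spectra $\BPG{G}{m}$ of height at least four, and their $G$-fixed points, the connective higher real K-theories, carry no $\E$-ring structure compatible with the multiplication of normed Real bordism. This includes the connective model of the spectrum that detects the Kervaire classes. We also prove that if a $2$-local $\E$-ring of height $n\ge 3$ has polynomial homotopy on $n$ generators of degrees $2w_1,\dots,2w_n$, then $2^{n-2}$ divides $\sum(w_i+1)$. Both results come from counting the zeros of the Jacobian of a power operation along a height stratum.
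\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The solution of the Kervaire invariant problem \cite{HHR} brought with it a supply of connective models for the Lubin--Tate theories at the prime $2$. For a nontrivial cyclic $2$-group $G$, let $\MUG$ be the norm of Real bordism from $C_2$ to $G$. Its quotient $\BPG{G}{m}$ has chromatic height $n=m|G|/2$ by \cite{BHSZ}, and the fixed points of this quotient are the \textit{connective higher real K-theories} of \cite{CH}. There are two reasons to hope that they might be $\E$-rings.
\begin{itemize}
\item The first examples are. For $G=C_2$ and $m=1,2$, there are $\E$-forms with fixed points $\mathrm{ko}$ and $\mathrm{tmf}_0(3)$, the second by work of Hill--Meier \cite{HM}. For $G=C_4$ and $m=1$, one expects to find $\mathrm{tmf}_0(5)$ in the same way.
\item The periodic theories being modeled are. By the Goerss--Hopkins--Miller theorem, $G$ acts on Lubin--Tate theory through $\E$-maps at every one of these heights.
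\end{itemize}
Outside the first examples, the existence of ring structures on $\BPG{G}{m}$ is recorded as unknown in \cite[Remark 2.3]{CH}.

In this paper, we settle the $\E$ case of this problem at all heights $n\ge 4$, in the negative. The obstruction is global. An $\E$-structure would produce power operations over a weighted projective stack, and their Jacobian cuts out a divisor of known degree. We intersect this divisor with the curve of points of height at least $n-1$. A local symmetry forces each intersection multiplicity to be divisible by $2^{n-2}$, and the total is not divisible enough.

\subsection{Summary of results}
The spectrum $\BPG{G}{m}$ depends on a choice of generators, so we begin by saying which variants we allow.

\begin{definitioni}\label{def form}
Let $m\ge 1$ and $n=m|G|/2$. A \textit{form of $\BPG{G}{m}$} is an $\MUG$-module $R$ in genuine $G$-spectra, with a module map $\eta:\MUG\to R$, such that:
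\begin{enumerate}[label=(\roman*)]
\item The map $\eta$ identifies the underlying homotopy $A=\pi_*^eR$ with $A'$ or with $A'\otimes\Z_2$, where $A'$ is a quotient ring of $\pi_*^e\MUG$ which is polynomial over $\Z_{(2)}$, on $|G|/2$ generators in each of the degrees $2(2^i-1)$ for $1\le i\le m$.
\item The ring $A/(2,v_1,\dots,v_n)$ is finite.
\end{enumerate}
We call $n$ the \textit{height} of $R$.
\end{definitioni}

The usual $\BPG{G}{m}$ is a form, condition (ii) being \cite[Corollary 3.2]{CH}. The $2$-completion and the Borel completion of a form are again forms. The next theorem therefore applies to homotopy fixed points as well.

\begin{theoremi}\label{main}
Let $R$ be a form of $\BPG{G}{m}$ of height $n\ge 4$.
\begin{enumerate}[label=(\alph*)]
\item There is no $\E$-algebra structure on $R$, in genuine or in Borel $G$-spectra, for which $\eta$ is a homotopy ring map on underlying spectra.
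\item There is no $\E$-ring structure on the spectrum $R^G$ for which $\eta^G$ is a homotopy ring map.
\item If $n\ge 5$ or $G=C_2$, then \textup{(b)} holds for $R^H$ and $\eta^H$ for every subgroup $H\subseteq G$.
\end{enumerate}
\end{theoremi}

Let us record what this does and does not decide.
\begin{itemize}
\item The only pairs $(G,m)$ that can have an equivariant $\E$-form are $(C_2,1)$, $(C_2,2)$, $(C_2,3)$ and $(C_4,1)$. The first two do. We make no claim about the other two.
\item Part (b) applies to $\mathrm{eo}_4=\BPG{C_8}{1}^{C_8}$, the connective model of the detecting spectrum $\Omega$ of \cite{HHR}.
\item For $\BPG{C_4}{2}$ and $\BPG{C_8}{1}$, the obstruction needs the whole group. It does not apply to fixed points under proper subgroups.
\end{itemize}

The same count constrains any $\E$-ring with polynomial homotopy, with no group present.

\begin{theoremi}\label{polynomial}
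Let $n\ge 3$, and let $R$ be an $\E$-ring whose homotopy ring is polynomial over $\Z_{(2)}$ or $\Z_2$, on generators of positive degrees $2w_1,\dots,2w_n$. If $\pi_*(R)/(2,v_1,\dots,v_n)$ is finite, then
$$
\sum_{i=1}^n(w_i+1)\equiv 0 \pmod{2^{n-2}}.
$$
\end{theoremi}

For instance, such a ring can have all of its generators in degree $2$ only if $n\le 4$.

Both theorems rest on a local statement. By a \textit{smooth even periodic ring of dimension $n$} we mean an $\E$-ring $S$ with $\pi_{\mathrm{odd}}(S)=0$ and a unit in $\pi_2(S)$, whose formal group is Landweber exact, and such that $\pi_0(S)$ is smooth of relative dimension $n-1$ over $\Z_{(2)}$ or $\Z_2$. Write $\omega=\pi_2(S)$, and $K$ for the canonical bundle of $\pi_0(S)$.

\begin{theoremi}\label{local}
Let $S$ be a smooth even periodic ring of dimension $n\ge 3$. There is a section
$$
\Delta_S\in \mathrm H^0\big(\Spec(\pi_0(S)/2);\ \omega^{n}\otimes K^{-1}\big),
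$$
compatible with those $\E$-ring maps which are \'etale on $\pi_0$, with the following properties at each $\overline{\F}_2$-point $x$.
\begin{enumerate}[label=(\alph*)]
\item If $x$ has height $n$, then $\Delta_S(x)\ne 0$.
\item If $x$ has height $n-1$, then the locus of height $\ge n-1$ is a smooth curve near $x$. The order of vanishing of $\Delta_S$ at $x$ along this curve is either infinite or divisible by $2^{n-2}$.
\end{enumerate}
\end{theoremi}

\subsection{Related work}
The closest earlier result is Lawson's theorem \cite{Lawson} that $\BP\langle n\rangle$ is not an $\mathbb E_{12}$-ring for $n\ge 4$ at the prime $2$, extended to odd primes by Senger \cite{Senger}. It gives the case $G=C_2$ of Theorem \ref{main}(a), and the case of (c) with $G=C_2$ and $H$ trivial, in a stronger form. Its proof uses secondary operations in mod $2$ homology, and we make no use of it. On the positive side, $\BP\langle 2\rangle$ has an $\E$-form at $2$ by Lawson--Naumann \cite{LN}, and every $\BP\langle n\rangle$ has an $\mathbb E_3$-form by Hahn--Wilson \cite{HW}.

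The interpretation of power operations as isogenies is due to Ando \cite{Ando}, and we use it in the form given by Ando--Hopkins--Strickland \cite{AHS}. Dividing the differential of a Frobenius lift by $p$ is a classical device, and $\Delta_S$ is a relative of the Hasse invariants obtained this way in \cite{Mochizuki}. Theorem \ref{local}(a) is closely related to the Gross--Hopkins description of the canonical bundle of Lubin--Tate space \cite{GH}. To pass from a connective ring to even periodic ones we use descent along periodic complex bordism, which is the presentation of even periodization in \cite{Gregoric}; see also \cite{MM}.

\subsection{Notation and terminology}
Everything is localized at $2$, and $\cZ$ stands for either $\Z_{(2)}$ or $\Z_2$. We set $k=\overline{\F}_2$ and $W=W(k)$, and write $\varphi$ for the Frobenius of $W$. The smash product is denoted by $\otimes$.

For a formal group law, $v_i$ is the coefficient of $t^{2^i}$ in the $2$-series $[2](t)$, and $\two(t)=[2](t)/t$. The ideal $(2,v_1,\dots,v_{i-1})$ does not depend on the coordinate. Modulo this ideal, $v_i$ is a well-defined section of $\omega^{2^i-1}$, so it is invariant under strict isomorphisms. \textit{Landweber exact} means that each of $2,v_1,v_2,\dots$ is a non-zero-divisor modulo its predecessors. An element of degree $2w$ in a homotopy ring has \textit{weight} $w$.

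\section{The ramification section}\label{section Delta}

In this section we construct $\Delta_S$. Fix a smooth even periodic ring $S$ of dimension $n$, and set $O=\pi_0(S)$.

\subsection{The Jacobian of the total square}
Choose a coordinate $t$ on the formal group of $S$. Then $S^0(\mathrm BC_2)=O\ps t/[2](t)$, and the transfer ideal is generated by $\two(t)$. The total square is additive modulo transfers, so it defines a ring homomorphism
$$
P:O\to B:=O\ps t/\two(t).
$$
Since $\two(t)\equiv 2 \bmod t$, the element $t$ is a non-zero-divisor in $B$, it divides $2$, and $B/t=O/2$. Restriction to the trivial subgroup of $C_2$ shows that
\begin{equation}\label{frobenius}
P(y)\equiv y^2 \pmod t .
\end{equation}
The ring $B$ is $2$-adically separated, so $P$ is $\cZ$-linear.

\begin{cons}\label{cons Delta}
Let $\Omega=(\Omega_{O/\cZ}\otimes_OB)\oplus B\,dt$ be the module of continuous differentials of $O\ps t$, restricted to $B$. It is projective of rank $n$. The differential of an element of $B$ is well defined in $\Omega/B\,d\two$. Each $\alpha\in K=\Omega^{n-1}_{O/\cZ}$ therefore gives an element
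$$
P^*\alpha\wedge d\two\ \in\ \textstyle\bigwedge^n\Omega=(K\otimes_OB)\wedge dt .
$$
We claim that it is divisible by $t^{n-1}$. It is enough to treat $\alpha=dy_1\wedge\dots\wedge dy_{n-1}$. By \eqref{frobenius} we can lift $P(y_i)$ to a power series $y_i^2+tq_i$, with differential $2y_i\,dy_i+t\,dq_i+q_i\,dt$. This lies in $t\Omega+B\,dt$, because $t$ divides $2$. So does $d\two$. A wedge of $n$ elements of $t\Omega+B\,dt$ is divisible by $t^{n-1}$, as claimed.

We may thus define a $P$-semilinear map $\delta:K\to K\otimes_OB$ by
\begin{equation}\label{def delta}
P^*\alpha\wedge d\two=t^{n-1}\,\delta(\alpha)\wedge dt .
\end{equation}
Modulo $t$ it is Frobenius-semilinear. It is then the same as a linear map $K^{2}\to K$ over $O/2$, that is, a section $\bar\delta$ of $K^{-1}$. The \textit{ramification section} of $S$ is
$$
\Delta_S:=(dt)^n\otimes\bar\delta\ \in\ \mathrm H^0(\Spec(O/2);\ \omega^n\otimes K^{-1}).
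$$
\end{cons}

\begin{lemma}\label{natural}
The section $\Delta_S$ is independent of the coordinate $t$. It is compatible with $\E$-ring maps which are \'etale on $\pi_0$.
\end{lemma}

\begin{proof}
Let $\tilde t=u(t)\,t$ be another coordinate. The corresponding divided $2$-series is $\two(t)\cdot u([2](t))/u(t)$. Hence the element $d\two\in\Omega$ is multiplied by $u(0)/u(t)$, which is $1$ modulo $t$. On the right of \eqref{def delta}, the factors $t^{n-1}$ and $dt$ are together multiplied by $u(t)^{n-1}\,\partial\tilde t/\partial t$, which is $u(0)^n$ modulo $t$. So $\bar\delta$ is multiplied by $u(0)^{-n}$, while the generator $(dt)^n$ of $\omega^n$ is multiplied by $u(0)^n$. The second claim follows from the naturality of the total square.
\end{proof}

\subsection{Passage to complete local rings}
Let $x$ be a $k$-point of $\Spec(O)$, and let $O_x$ be the completed strict henselization at $x$. It is a power series ring over $W$ in $n-1$ variables. There is an even periodic $\E$-algebra $S_x$ over $S$ with $\pi_0(S_x)=O_x$. To obtain it, realize the strict henselization as a filtered colimit of \'etale $S$-algebras \cite[\S 7.5]{HA}, and complete at the maximal ideal \cite[\S 7.3]{SAG}.

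\begin{variant}\label{variant}
Construction \ref{cons Delta} and the independence of the coordinate apply to any ring $W\ps{y_1,\dots,y_d}$, with $d+1$ in place of $n$. The data needed are a formal group of finite height and a local homomorphism $P$ satisfying \eqref{frobenius}, and differentials are now continuous and taken over $W$. Writing $dy=dy_1\wedge\dots\wedge dy_d$, we define $j\in B$ by
$$
\delta(dy)=j\,dy .
$$
For $O_x$ and the total square of $S_x$, the class of $j$ modulo $t$ is the germ of $\Delta_S$ at $x$ in the given coordinates.
\end{variant}

In this situation $B$ is finite free over $W\ps{y_1,\dots,y_d}$. The derivative $[2]'(t)$ is $2$ times a unit, as one sees from the invariant differential, and it equals $t\cdot\partial_t\two$ in $B$. So $B$ becomes \'etale after inverting $2$, and the derivations $\partial/\partial y_i$ extend uniquely to $B[1/2]$. Set $\Jac(P)=\det(\partial P(y_i)/\partial y_l)$. The left side of \eqref{def delta} for $\alpha=dy$ is $\Jac(P)\cdot\partial_t\two\cdot dy\wedge dt$, whence
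\begin{equation}\label{jacobian}
\Jac(P)=(\text{unit of }B)\cdot \frac{t^{d+1}}{2}\cdot j .
\end{equation}

\begin{example}
For the curve $y^2+axy+y=x^3$ over $\Z_2\ps a$, Rezk \cite{Rezk} finds $B=\Z_2\ps a[t]/(t^3-at-2)$ and $P(a)=a^2+3t-at^2$. Formula \eqref{def delta} gives $j\equiv a^3+1 \bmod t$, the reduction of the discriminant $a^3-27$. Note that it does not vanish at the supersingular point $a=0$.
\end{example}

\section{Power operations near a point of finite height}\label{section local}

In this section we prove Theorem \ref{local}. We keep the notation of Section \ref{section Delta}, and let $h$ be the height of the point $x$. By Landweber exactness $1\le h\le n$. Let $\G$ be the formal group over $O_x$.

\subsection{Level structures}
Let $V$ be a finite $\F_2$-vector space and $T$ a complete Noetherian local $O_x$-algebra, with local structure map $i$. A \textit{level structure} is a homomorphism $\ell:V\to\G(T)$ such that the divisor $[\ell]=\sum_{a\in V}[\ell(a)]$ is contained in $\G[2]$. All of our homotopical input in this section is the following.

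\begin{theorem}[{\cite{Ando}, \cite[\S 3]{AHS}}]\label{AHS}
The power operations of $S_x$ assign to each $(i,\ell)$ a local homomorphism $\psi_\ell:O_x\to T$ and an isogeny $q_\ell:i^*\G\to\psi_\ell^*\G$ with kernel $[\ell]$, such that:
\begin{enumerate}[label=(\alph*)]
\item They are natural in $T$, and unchanged if $\ell$ is precomposed with an automorphism of $V$.
\item Let $\ell'$ be the restriction of $\ell$ to a subspace $V'$, and $\ell''$ the induced level structure of $V/V'$ on $\psi_{\ell'}^*\G$. Then $\psi_\ell=\psi_{\ell''}$ and $q_\ell=q_{\ell''}\circ q_{\ell'}$.
\item If $\ell$ is the zero homomorphism, then $\psi_\ell(y)=i(y)^{|V|}$, and $q_\ell$ is the relative Frobenius of degree $|V|$.
\item For the universal level structure with $V=\F_2$, which lives over $B$, we have $\psi_\ell=P$.
\end{enumerate}
\end{theorem}

Identify the special fiber of $\G$ with the Honda formal group $\Gamma$ of height $h$. This is defined over $\F_2$ and has $[2](t)=t^{2^h}$. Let $\Lambda=W\ps{u_1,\dots,u_{h-1}}$ be its Lubin--Tate ring, with the universal deformation defined over $\Z_2\ps{u_1,\dots,u_{h-1}}$. The map $\Lambda\to O_x$ classifying $\G$ is flat, because $2,v_1,\dots,v_{h-1}$ is a regular sequence in $O_x$. From now on we take the coordinate $t$ to be defined over $\Lambda$.

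Let $\ell$ be a level structure with $\dim V=r$. The quotient $i^*\G/[\ell]$ is a deformation of $\Gamma$, by way of the $r$-fold Frobenius $\Gamma\to\Gamma$. Theorem \ref{AHS}(c), applied over the residue field, says that $q_\ell$ identifies this deformation with $\psi_\ell^*\G$. In other words:
\begin{equation}\label{on Lambda}
\psi_\ell|_\Lambda\text{ is $\varphi^r$-semilinear over $W$, and classifies the deformation }i^*\G/[\ell].
\end{equation}
Deformations have no automorphisms, so $\psi_\ell|_\Lambda$ and $q_\ell$ are defined over any complete local $\Lambda$-algebra over which $\ell$ is. In particular, $P$ restricts to a map $P_\Lambda:\Lambda\to B_\Lambda:=\Lambda\ps t/\two(t)$, which again satisfies \eqref{frobenius}.

If $r=h$, then $[\ell]=\G[2]$. Multiplication by $2$ lifts the $h$-fold Frobenius of $\Gamma$, and so identifies $\G/\G[2]$ with $\G$ as a deformation. Thus:
\begin{equation}\label{full}
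\text{if $r=h$, then $\psi_\ell|_\Lambda$ is $\varphi^h$-semilinear and sends each $u_l$ to $i(u_l)$.}
\end{equation}

Let $D$ be the $\Lambda$-algebra that classifies level structures with $V=\F_2^h$. We use the following facts from \cite[\S 4]{Drinfeld} and \cite{Strickland}. The ring $D$ is regular local, and finite free over $\Lambda$. The coordinates of the images of any basis of $V$ form a regular system of parameters. The extension $\Lambda[1/2]\to D[1/2]$ is Galois with group $\GL_h(\F_2)$, so the ring of invariants of $D$ is $\Lambda$, by normality.

\subsection{Smoothness over Lubin--Tate space}
A flat map between regular local rings can have a singular closed fiber. Power operations rule this out.

\begin{prop}\label{smooth}
There is an isomorphism of $\Lambda$-algebras $O_x\cong\Lambda\ps{z_1,\dots,z_{n-h}}$.
\end{prop}

\begin{proof}
Let $\ell$ be the universal level structure over $O_x\otimes_\Lambda D$. By Theorem \ref{AHS}(a), the map $\psi_\ell$ lands in the $\GL_h(\F_2)$-invariants. These are equal to $O_x$, since $O_x$ is flat over $\Lambda$. We obtain a local endomorphism $\psi$ of $O_x$. By \eqref{full}, it restricts to an automorphism of $\Lambda$.

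Set $\bar O=O_x/\m_\Lambda O_x=(O_x\otimes_\Lambda D)/\m_D$. Over $\bar O$ the homomorphism $\ell$ is zero, so $\psi$ induces the $h$-fold Frobenius of $\bar O$ by Theorem \ref{AHS}(c). In particular the closed fiber of $\psi$ is Artinian. A local map between regular local rings of the same dimension with Artinian closed fiber is flat \cite[Theorem 23.1]{Matsumura}. Hence $\psi$ is flat.

Because $\psi(\m_\Lambda)=\m_\Lambda$, the base change of $\psi$ along $O_x\to\bar O$ is the $h$-fold Frobenius of $\bar O$. That map is therefore flat, and $\bar O$ is regular by Kunz's theorem \cite{Kunz}. It has dimension $n-h$. Lifting a regular system of parameters gives a surjection $\Lambda\ps{z_1,\dots,z_{n-h}}\to O_x$ between domains of dimension $n$, which must be an isomorphism.
\end{proof}

\subsection{Points of height $n$}
Variant \ref{variant} applies to $P_\Lambda$, with $d=h-1$, and gives an element $j_\Lambda\in B_\Lambda$.

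\begin{prop}\label{unit}
The element $j_\Lambda$ is a unit.
\end{prop}

\begin{proof}
Let $e_1,\dots,e_h$ be the standard basis of $\F_2^h$, and $\ell$ the universal level structure over $D$. Let $\psi_r:\Lambda\to D$ be the map \eqref{on Lambda} for the span of $e_1,\dots,e_r$. Let $t_r\in D$ be the coordinate of the image of $\ell(e_r)$ in $\psi_{r-1}^*\G$. The pair $(\psi_{r-1},t_r)$ defines a local map $\beta_r:B_\Lambda\to D$, and $\psi_r=\beta_r\circ P_\Lambda$.

Since $D[1/2]$ is \'etale over $\Lambda[1/2]$, each $\psi_r$ has a Jacobian in $D[1/2]$ with respect to $u_1,\dots,u_{h-1}$. The chain rule gives $\Jac(\psi_r)=\beta_r(\Jac(P_\Lambda))\cdot\Jac(\psi_{r-1})$. We have $\Jac(\psi_0)=1$, and $\Jac(\psi_h)=1$ by \eqref{full}. Using \eqref{jacobian}, we find
$$
1=(\text{unit of }D)\cdot\frac{(t_1\cdots t_h)^h}{2^h}\cdot\prod_{r=1}^h\beta_r(j_\Lambda).
$$
The isogeny $\psi_{r-1}^*\G\to\psi_r^*\G$ is given by a unit multiple of the series $t(t-t_r)$, so its derivative at the origin is a unit times $t_r$. The composite of these $h$ isogenies is multiplication by $2$. Hence $t_1\cdots t_h$ is a unit times $2$.

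It follows that the product of the elements $\beta_r(j_\Lambda)\in D$ is a unit. So $\beta_1(j_\Lambda)$ is a unit, and so is $j_\Lambda$, because $\beta_1$ is local.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}(a)]
If $h=n$, then $O_x=\Lambda$ by Proposition \ref{smooth}, and $j=j_\Lambda$ is a unit by Proposition \ref{unit}.
\end{proof}

\subsection{Points of height $n-1$}
Now suppose that $h=n-1\ge 2$. By Proposition \ref{smooth} we have $O_x=\Lambda\ps z$ and $B=B_\Lambda\ps z$. The locus of height $\ge n-1$ has completed local ring $k\ps z$, so it is a smooth curve near $x$. Let $\mu$ be the order of vanishing of $\Delta_S$ along it, that is, the order of the image of $j$ in $k\ps z$. We assume that $\mu$ is finite.

Set $f=P(z)\in B_\Lambda\ps z$, and let a prime denote $\partial/\partial z$. Since $P$ carries $\Lambda$ into $B_\Lambda$, we have $\Jac(P)=\Jac(P_\Lambda)\cdot f'$. Applying \eqref{jacobian} to both Jacobians and using Proposition \ref{unit} gives
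\begin{equation}\label{derivative}
f'=(\text{unit})\cdot t\cdot j .
\end{equation}
So $\mu$ counts the critical points of a double cover of the formal disc. We will show that the deck transformations of these double covers commute with each other, and permute the critical points.

\begin{cons}\label{cons involution}
Let $V=\F_2^h$, and let $\ell$ be the universal level structure over $O_x\otimes_\Lambda D=D\ps z$. For a subspace $U\subseteq V$, set $f_U=\psi_{\ell|_U}(z)$. By Theorem \ref{AHS}(c), we have $f_U\equiv z^{|U|} \bmod \m_D$. Weierstrass division then shows that $D\ps z$ is free of rank $|U|$ over its subring $D\ps{f_U}$, with basis $1,z,\dots,z^{|U|-1}$.

For nonzero $a\in V$, let $t_a\in D$ be the coordinate of $\ell(a)$, and write $f_a=f_{\{0,a\}}$. This is the image of $f$ under $t\mapsto t_a$. By \eqref{derivative},
$$
f_a'=t_a\,j_a
$$
for a series $j_a\in D\ps z$ whose reduction modulo $\m_D$ has order $\mu$.

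Let $\sigma_a$ be the conjugation of the quadratic extension $D\ps{f_a}\subseteq D\ps z$. It is a nontrivial involution, and $\sigma_a(z)=r_a-z$, where $r_a\in D\ps{f_a}$ is the trace of $z$. By Weierstrass preparation, $f_a(Z)-f_a(z)$ is a unit multiple of $(Z-z)(Z-\sigma_a(z))$ in $D\ps{z,Z}$. Differentiating in $Z$ and setting $Z=z$ gives an equality of ideals
\begin{equation}\label{different}
(z-\sigma_a(z))=(f_a')=(t_a\,j_a).
\end{equation}
\end{cons}

\begin{lemma}\label{action}
With $\sigma_0=\mathrm{id}$, the assignment $a\mapsto\sigma_a$ is an action of $V$ on the $D$-algebra $D\ps z$.
\end{lemma}

\begin{proof}
Let $a\ne b$ be nonzero. We first show that $\sigma_a\ne\sigma_b$. The elements $t_a$ and $t_b$ belong to a regular system of parameters of $D$. So $t_a$ is a prime element of $D\ps z$ which does not divide $t_b$. Nor does it divide $j_b$, which is nonzero modulo $\m_D$. Hence $(t_aj_a)\ne(t_bj_b)$, and $\sigma_a\ne\sigma_b$ by \eqref{different}.

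Next let $U$ be the plane spanned by $a$ and $b$. We claim that $f_U\in D\ps{f_a}$. Write $\psi_a$ for the operation attached to $\{0,a\}$. Let $t''$ be the coordinate of the image of $\ell(b)$ in $\psi_a^*\G$. By the remarks after \eqref{on Lambda}, we have $\psi_a(\Lambda)\subseteq D$ and $t''\in D$. By Theorem \ref{AHS}(b) and (d), we have $\psi_{\ell|_U}=\gamma\circ P$, where $\gamma:B_\Lambda\ps z\to D\ps z$ is the local map which extends $\psi_a$ and sends $t$ to $t''$. This map carries $B_\Lambda$ into $D$ and $z$ to $f_a$. So $f_U=\gamma(f)$ is a power series in $f_a$ over $D$, as claimed.

The same holds with $b$ or $a+b$ in place of $a$. Thus $\sigma_a$, $\sigma_b$ and $\sigma_{a+b}$ are three distinct nontrivial involutions of $D\ps z$ over $D\ps{f_U}$. This is an extension of domains of degree $4$, so it has at most four automorphisms. Its automorphism group is therefore a Klein four-group, and $\sigma_a\sigma_b=\sigma_{a+b}$.
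\end{proof}

\begin{proof}[Proof of Theorem \ref{local}(b)]
Fix a nonzero $a\in V$. Let $C$ be an algebraic closure of the fraction field of $D$, and consider
$$
Y=\Spec\big(D\ps z/(z-\sigma_a(z))\otimes_DC\big).
$$
The element $t_a$ is invertible in $C$, and $D\ps z/(j_a)$ is free of rank $\mu$ over $D$. By \eqref{different}, the $C$-scheme $Y$ is therefore finite of length $\mu$. The ideal $(z-\sigma_a(z))$ is generated by all the elements $g-\sigma_a(g)$. Since $V$ is abelian, this ideal is stable under the action of Lemma \ref{action}, and $V/\{0,a\}$ acts on $Y$.

We claim that it acts freely on the points of $Y$. A point is a $D$-algebra map $\rho:D\ps z\to C$ with $\rho\sigma_a=\rho$. Suppose that also $\rho\sigma_b=\rho$ for some $b\notin\{0,a\}$. Then $\rho\sigma_c=\rho$ for each $c\in\{a,b,a+b\}$. Write $s_c=\sigma_c(z)=r_c-z$. As $r_c$ is a power series in $f_c$, its derivative lies in the ideal $(f_c')=(z-s_c)$, which $\rho$ kills. Hence $\rho(s_c')=-1$ for all three values of $c$. On the other hand $s_{a+b}=s_b(s_a)$, so the chain rule gives
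$$
s_{a+b}'=\sigma_a(s_b')\cdot s_a' .
$$
Applying $\rho$ yields $-1=1$, which is false in $C$.

So a group of order $2^{h-1}=2^{n-2}$ acts on $Y$, freely on its points. Local lengths are constant along orbits, and therefore $2^{n-2}$ divides $\mu$.
\end{proof}

\begin{remark}
The picture to have in mind is the quotient of the universal deformation $\G$ by $\pm1$, whose ring of functions is the Lubin--Tate cohomology of $\mathbf{HP}^\infty$. There $\sigma_a$ is translation by $\ell(a)$. Its fixed points are the $2^h$ solutions of $2y=\ell(a)$, taken up to sign, so that there are exactly $2^{h-1}$ of them.
\end{remark}

\section{The global obstruction}\label{section global}

The rings we wish to study are neither periodic nor, in general, even. In this section we extract smooth even periodic rings from them, and add up the local contributions of Theorem \ref{local}.

\subsection{Even periodic charts}
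Let $\MUP$ be periodic complex bordism with its Thom $\E$-structure. By Quillen's theorem, the cosimplicial ring $\pi_0(\MUP^{\otimes\bullet+1})$ presents the moduli stack $\MFG$ of formal groups. For a spectrum $Q$, the group $\pi_j(Q\otimes\MUP)$ descends to a quasi-coherent sheaf $\sF_j(Q)$ on $\MFG$. If $Q$ is an $\E$-ring, then $\sF_0(Q)$ is a sheaf of commutative algebras. We set
$$
\mM_Q:=\Spec_{\MFG}(\sF_0(Q)),
$$
and view $\sF_1(Q)$ as a sheaf on $\mM_Q$.

\begin{definition}
Let $\mX$ be a stack over $\MFG$. An $\E$-ring $Q$ \textit{realizes} $\mX$ if $\mX$ is isomorphic over $\MFG$ to an open substack of $\mM_Q$ on which $\sF_1(Q)$ vanishes. A \textit{chart} of $\mX$ is an \'etale map $\Spec(O)\to\mX$ along which $\omega$ is trivializable.
\end{definition}

The following standard descent argument produces affine pieces of what \cite{Gregoric} calls the even periodization of $\Spec(Q)$.

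\begin{lemma}\label{charts}
Suppose that $Q$ realizes $\mX$. Then each chart $\Spec(O)\to\mX$ functorially determines an $\E$-ring $S$ with $\pi_{\mathrm{odd}}(S)=0$ and $\pi_{2w}(S)=\mathrm H^0(\Spec(O);\omega^w)$. The formal group of $S$ is the one classified by $\Spec(O)\to\MFG$.
\end{lemma}

\begin{proof}
Set $T^\bullet=Q\otimes\MUP^{\otimes\bullet+1}$. Then $\Spec(\pi_0T^\bullet)$ is the \v Cech nerve of an affine faithfully flat cover of $\mM_Q$. Let $\Spec(O^\bullet)$ be its pullback to the chart. Each $O^s$ is \'etale over $\pi_0T^s$. \'Etale algebras over an $\E$-ring, and maps out of them, are determined on $\pi_0$ by \cite[\S 7.5]{HA}. So $O^\bullet$ lifts, uniquely and functorially, to a cosimplicial $\E$-algebra $S^\bullet$ over $T^\bullet$ with $\pi_*S^\bullet=O^\bullet\otimes_{\pi_0T^\bullet}\pi_*T^\bullet$.

The odd homotopy groups of $S^\bullet$ vanish, by the hypothesis on $\sF_1(Q)$. The cosimplicial group $\pi_{2w}S^\bullet$ is the descent complex of $\omega^w$ along the faithfully flat map $O\to O^0$. The Bousfield--Kan spectral sequence of $S=\mathrm{Tot}(S^\bullet)$ is thus concentrated on the zero line, and gives the stated homotopy groups. Over $O^\bullet$, the formal group of $S$ is identified with that of $\MUP^{\otimes\bullet+1}$, and this identification descends to $O$.
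\end{proof}

\subsection{Counting on a weighted projective stack}
For this subsection, fix $n\ge 3$ and the following data.
\begin{itemize}
\item A graded ring $A=\cZ[x_1,\dots,x_n]$, with $x_i$ of weight $w_i>0$, and a graded formal group law $F$ over $A$ such that $A/(2,v_1,\dots,v_n)$ is finite.
\item A finite $2$-group $H$ acting on $A$ by graded $\cZ$-algebra automorphisms, with a lift of the action to $F$ by strict isomorphisms.
\end{itemize}
They define a map to $\MFG$ from the quotient stack
$$
\mX(A,H):=\big(\Spec(A)\smallsetminus V(x_1,\dots,x_n)\big)\big/(\mathbb G_m\times H).
$$
Set $N=\sum_{i=1}^n(w_i+1)$.

\begin{theorem}\label{count}
Suppose that some $\E$-ring realizes $\mX(A,H)$. Then $2^{n-2}$ divides $N$. If $n$ is even, then $2^{n-3}|H|$ divides $N$ as well.
\end{theorem}

\begin{proof}
Write $\mX=\mX(A,H)$. This stack is smooth of relative dimension $n-1$ over $\cZ$. The elements $v_1,\dots,v_n$ form a homogeneous system of parameters of $A/2$, hence a regular sequence. So the formal group on every chart is Landweber exact, and the rings of Lemma \ref{charts} are smooth even periodic of dimension $n$.

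For $1\le h\le n$, the map $\Spec(A/(v_h-1))\to\mX$ is a chart. Indeed, the action map $\mathbb G_m\times\Spec(A/(v_h-1))\to\Spec(A[v_h^{-1}])$ is a torsor under the roots of unity of odd order $2^h-1$, and so is \'etale. These charts cover the special fiber $\mX_{\F_2}$, and their fiber products over $\mX$ are again charts. By Lemma \ref{natural}, the ramification sections glue to a section $\Delta$ of $\omega^n\otimes K^{-1}$ on $\mX_{\F_2}$.

Pull $\Delta$ back to the weighted projective stack $\mX(A,1)_{\F_2}$. There $\omega=\mathcal O(1)$, and $K=\mathcal O(-\sum w_i)$ by the Euler sequence. We may therefore regard $\Delta$ as a homogeneous element of $A/2$ of weight $N$.

A nonzero common zero of $v_1,\dots,v_{n-1}$ in $k^n$ has height $n$, so $\Delta$ does not vanish there, by Theorem \ref{local}(a). Thus $v_1,\dots,v_{n-1},\Delta$ is a homogeneous system of parameters. The ring $k[x_1,\dots,x_n]$ is free over the subring they generate, and its rank can be read off from Hilbert series. Taking the fiber over $(0,\dots,0,1,0)$, we get
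\begin{equation}\label{bezout}
\dim_k k[x_1,\dots,x_n]/(v_1,\dots,v_{n-2},\,v_{n-1}-1,\,\Delta)
=N\cdot\frac{\prod_{i=1}^{n-1}(2^i-1)}{\prod_{i=1}^nw_i}.
\end{equation}

Let $\Sigma\subseteq k^n$ be the set of solutions of $v_1=\dots=v_{n-2}=0$ and $v_{n-1}=1$. These are the points of height $n-1$ in the chart $\Spec(A/(v_{n-1}-1))$. The left side of \eqref{bezout} is $\sum_{x\in\Sigma}\mu_x$, where $\mu_x$ is the order of vanishing from Theorem \ref{local}(b). Each $\mu_x$ is finite, hence divisible by $2^{n-2}$. Since the numbers $2^i-1$ are odd, $2^{n-2}$ divides $N$.

Suppose now that $n$ is even. The group $H$ preserves $\Sigma$, because it acts through strict isomorphisms. The number $\mu_x$ depends only on the image of $x$ in $\mX$, so it is constant on orbits. The map $\mX\to\MFG$ is representable, being an open immersion followed by an affine map. So the stabilizer $H_x$ embeds in the automorphism group of a formal group of height $n-1$, and thus in a central division algebra over $\mathbf Q_2$ of odd degree $n-1$.

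Such an algebra does not contain $\mathbf Q_2(\sqrt{-1})$, so it has no element of order $4$, and its only element of order $2$ is $-1$. Therefore $|H_x|\le 2$. Each orbit contributes a multiple of $2^{n-3}|H|$ to \eqref{bezout}, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{polynomial}]
The ring $R$ is even, hence complex orientable. With $A=\pi_*(R)$, we have $\pi_*(R\otimes\MUP)=A\otimes_{\MU_*}\MU_*(\MUP)$. This says that $\sF_1(R)=0$ and $\mM_R=\Spec(A)/\mathbb G_m$. So $R$ realizes $\mX(A,1)$, and Theorem \ref{count} applies.
\end{proof}

\section{Connective higher real K-theories}

It remains to identify the stack attached to the fixed points of a form $R$ of $\BPG{G}{m}$. Let $A=\pi_*^eR$, and let $H\subseteq G$ be a subgroup.

\subsection{The stack of the fixed points}
We recall some facts about $\MUG$ from \cite[\S 5]{HHR}; see also \cite{BHSZ}. The group $G$ acts on the formal group law of $\pi_*^e\MUG$ by strict isomorphisms. The element $c$ of order $2$ acts by $(-1)^w$ in weight $w$, and its strict isomorphism is $-[-1](t)$. All of this passes to $A$, since $\eta$ is an equivariant module map. For each nontrivial subgroup $J\subseteq G$, the geometric fixed points $\Phi^J\MUG$ form a smash power of $\mathrm{MO}$.

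\begin{prop}\label{fixed}
Suppose that $R^H$ is given an $\E$-ring structure, and that one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item The map $\eta^H$ is a homotopy ring map.
\item The spectrum $R^e$ has a homotopy ring structure for which $\eta^e$ and the restriction $R^H\to R^e$ are both homotopy ring maps.
\end{enumerate}
Then $R^H$ realizes $\mX(A,H)$.
\end{prop}

\begin{proof}
Since $R^e$ is an $\MU$-module with even homotopy $A$, we have $\sF_1(R^e)=0$, and $\sF_0(R^e)$ is the pushforward of the structure sheaf of $\Spec(A)/\mathbb G_m$. It is thus a sheaf of algebras with an $H$-action, and we call this multiplication \textit{standard}. Restriction gives a map of sheaves $\sF_0(R^H)\to\sF_0(R^e)^H$.

The stack $\mX(A,H)$ lies over the open substack of $\MFG$ of height $\le n$. That substack has the flat cover $\Spec(\pi_0E)$, where $E=\MUP[v_n^{-1}]$, and we work on this cover. Set $M=\pi_0(R^e\otimes E)$. This ring is a localization of a polynomial ring over $\cZ$ at an element not divisible by $2$, so it is $2$-adically separated. Let $U\subseteq\Spec(M)$ be the open subset where some generator $x_i$ of $A$ is nonzero. It contains all the points of characteristic $2$, since those have finite height.

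\textit{Step 1: $H$ acts freely on $U$.} Otherwise $c\in H$ fixes a geometric point of $U$. This point lies over some nonzero point $y$ of $\Spec(A)$, and some element $(\lambda,c)\in\mathbb G_m\times H$ fixes $y$ and acts trivially on its formal group. Looking at the Lie algebra shows that $\lambda=1$. In characteristic $0$ this is impossible, because all generators of $A$ have odd weight, so that $c(y)=-y$. In characteristic $2$ it gives $[-1](t)=t$, so $[2](t)=0$, contrary to finite height.

It follows that $M^H\to M$ is an $H$-Galois extension over the open subset $U/H\subseteq\Spec(M^H)$. The Tate cohomology $\widehat{\mathrm H}{}^*(H;M)$ is an $M^H$-module which vanishes on this subset. It is also killed by $|H|$, so it is supported in characteristic $2$. Hence it is zero.

\textit{Step 2: the additive structure.} Give $E$ the trivial action, and consider the $H$-spectrum $Y=R\otimes E$, which has $Y^H=R^H\otimes E$. We have $\mathrm{MO}\otimes E=0$, since the formal group of this ring is both additive in characteristic $2$ and of finite height. For $1\ne J\subseteq H$, the spectrum $\Phi^JY=\Phi^JR\otimes E$ is a module over $\Phi^J\MUG\otimes E=0$, and so vanishes. Thus $Y\simeq \mathrm EH_+\otimes Y$, and the Adams isomorphism gives $Y^H\simeq(Y^e)_{\mathrm hH}$.

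By Step 1, the homotopy orbit spectral sequence collapses, and the norm $M_H\to M^H$ is bijective. So $\pi_1(R^H\otimes E)=0$, the transfer $M\to\pi_0(R^H\otimes E)$ is surjective, and restriction is an isomorphism
\begin{equation}\label{invariants}
\pi_0(R^H\otimes E)\cong M^H .
\end{equation}

\textit{Step 3: the multiplication.} By Definition \ref{def form}(i), the image of $\pi_0((\MUG)^e\otimes E)$ is $2$-adically dense in $M$. In case (ii), the given multiplication on $M$ agrees with the standard one on this image, hence everywhere by separatedness. So \eqref{invariants} is a ring isomorphism for the standard multiplication.

In case (i), consider the map $\pi_0((\MUG)^H\otimes E)\to M^H$. It is multiplicative for the product coming from $R^H$, by hypothesis. It is multiplicative for the standard product, since it factors through the underlying ring of $\MUG\otimes E$. Its image is dense, because it commutes with transfers and the transfer from $M$ is surjective. So the two products agree in this case too.

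We conclude that, over the locus of height $\le n$, the sheaf $\sF_1(R^H)$ vanishes and $\mM_{R^H}$ is the relative spectrum of $\sF_0(R^e)^H$. The resulting map $\mX(A,H)\to\mM_{R^H}$ pulls back to the open immersion $U/H\to\Spec(M^H)$ on a flat cover. It is therefore an open immersion.
\end{proof}

\subsection{Proof of the main theorem}
All that is left is to compare powers of $2$.

\begin{proof}[Proof of Theorem \ref{main}]
The ring $A$ has $|G|/2$ generators of weight $2^i-1$ for each $1\le i\le m$. Hence
$$
N=\frac{|G|}{2}\sum_{i=1}^m2^i=|G|\,(2^m-1),
$$
and the largest power of $2$ dividing $N$ is $|G|$. Suppose that an $\E$-ring realizes $\mX(A,H)$. By Theorem \ref{count}, the number $2^{n-2}$ divides $|G|$, and $|G|$ divides $2n$ by the definition of $n$. For $n\ge 4$, this forces $n=4$ and $|G|\ge 4$. In that case $n$ is even, so Theorem \ref{count} also shows that $2|H|$ divides $|G|$, and hence $H\ne G$.

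Thus no $\E$-ring realizes $\mX(A,G)$, and none realizes any $\mX(A,H)$ if $n\ge5$ or $G=C_2$. Parts (b) and (c) now follow from case (i) of Proposition \ref{fixed}.

For (a), a genuine $\E$-structure gives a Borel one, so it suffices to exclude the latter. Replace $R$ by its Borel completion $F(\mathrm EG_+,R)$, which is again a form. Then $R^G=(R^e)^{\mathrm hG}$ is an $\E$-ring, and the restriction to $R^e$ is a ring map. By case (ii) of Proposition \ref{fixed}, it realizes $\mX(A,G)$, which is impossible.
\end{proof}

\end{document}
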